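\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremA}{Theorem A}

\title{Accessible Cremer Points of Quadratic Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A {\bf Cremer point} is an irrationally indifferent periodic point at which the dynamics is not linearizable. A question going back at least to 1990 asks whether an external ray can land at such a point. We answer it affirmatively. For every non-Brjuno number $\theta$ of sufficiently high type, almost every ray whose angle is Sturmian of slope $\theta$ lands at the Cremer fixed point of $e^{2\pi i\theta}z+z^2$, and the removal of this point breaks the Julia set into continuum many components. The main tool applies to all polynomials with connected Julia set. It bounds the mean number of times that a ray crosses an annulus away from the postcritical set, uniformly over all invariant measures on the circle of angles.
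\end{abstract}

\maketitle
\tableofcontents

\section{Motivations and Results}

Let $f$ be a monic polynomial of degree $d\ge2$ whose filled Julia set $K$ is connected, and let $J=\partial K$. Denote by $\Psi:\{|\zeta|>1\}\to\bbC\setminus K$ the conformal map with $\Psi(\zeta)/\zeta\to1$ at infinity. The {\bf external ray} of angle $t\in\bbT=\bbR/\bbZ$ is the path $\gamma_t(s)=\Psi(e^{s+2\pi it})$, $s>0$. With $\sigma(t)=d\cdot t$ we have $f(\gamma_t(s))=\gamma_{\sigma(t)}(d\cdot s)$. The accumulation points of $\gamma_t(s)$ as $s\to0$ form a continuum $\Lim(t)\subset J$, the {\bf limit set} of the ray, and $f(\Lim(t))=\Lim(\sigma(t))$. The ray {\bf lands} at $z$ if $\Lim(t)=\{z\}$. A point is {\bf accessible} if some ray lands at it, and {\bf biaccessible} if at least two rays do.

Every repelling or parabolic periodic point is the landing point of a periodic ray, and periodic rays land at no other points \cite[\S18]{Milnor}. The remaining periodic points of $J$ are the {\bf Cremer points}. The basic examples occur in the family
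\[
P_\theta(z)=e^{2\pi i\theta}z+z^2,\qquad \theta\in(0,1)\setminus\mathbb{Q}.
\]
Let $a_n$ be the partial quotients of $\theta$ and $p_n/q_n$ its convergents. By the theorems of Brjuno and Yoccoz \cite{Yoccoz}, $0$ is a Cremer point of $P_\theta$ exactly when $\theta$ is {\bf non-Brjuno}, that is, when $\sum q_n^{-1}\log q_{n+1}=\infty$. Two questions on this situation appear in the problem list \cite{Bielefeld}: {\em Does any external ray land at the Cremer point? How many components does $J\setminus\{0\}$ have?}

The earlier results closest to these questions are the following. Kiwi \cite{Kiwi} proves that the critical point of a quadratic polynomial with a Cremer fixed point is not accessible. Schleicher and Zakeri \cite{SZ} prove that every biaccessible point of such a polynomial is eventually mapped to the Cremer point, and leave undecided whether there are any. S{\o}rensen \cite{Sorensen} constructs parameters for which a ray accumulates both at the Cremer point and at its other preimage. Blokh, Buff, Ch\'eritat and Oversteegen \cite{BBCO} construct Cremer Julia sets for which Lebesgue almost every prime end impression is a point. We know of no earlier example of an accessible Cremer point of a polynomial.

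We answer both questions for an explicit class of rotation numbers. For $x\in[0,1)$, define the {\bf Sturmian angle} of slope $\theta$ and intercept $x$ by
\[
t_\theta(x)=\sum_{n\ge1}\frac{\lfloor x+n\theta\rfloor-\lfloor x+(n-1)\theta\rfloor}{2^n}.
\]
See \cite{BS} for the combinatorics of these angles.

\begin{theorem}\label{main}
There is an integer $N$ with the following property. Let $\theta$ be a non-Brjuno number with $a_n\ge N$ for all $n\ge1$, and let $J$ be the Julia set of $P_\theta$.
\begin{enumerate}
\item For Lebesgue almost every $x\in[0,1)$, the ray of angle $t_\theta(x)$ lands at the Cremer point $0$. In particular, uncountably many rays land at $0$.
\item The set $J\setminus\{0\}$ has continuum many components.
\end{enumerate}
\end{theorem}

The condition $a_n\ge N$, usually called {\bf high type}, comes from the renormalization theory of Inou and Shishikura \cite{IS}. We use this theory only through two known results on the {\bf postcritical set} $\Lambda$, the closure of the forward orbit of the critical value of $P_\theta$. A compact set $B\subset\bbC$ is a {\bf Cantor bouquet at $0$} if there is a homeomorphism $\Theta$ of $\bbC$ with $\Theta(0)=0$ and
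\[
\Theta(B)=\left\{re^{2\pi i\varphi}:\ \varphi\in\bbT,\ 0\le r\le b(\varphi)\right\},
\]
where the function $b:\bbT\to[0,1]$ has two properties:
\begin{itemize}
\item[(B1)] the sets $\{b=0\}$ and $\{b>0\}$ are both dense;
\item[(B2)] at every $\varphi\in\bbT$, both one-sided upper limits of $b$ equal $b(\varphi)$.
\end{itemize}
The {\bf hair} of $B$ in direction $\varphi$ is $B_\varphi=\Theta^{-1}\left(\{re^{2\pi i\varphi}:0\le r\le b(\varphi)\}\right)$. It reduces to $\{0\}$ when $b(\varphi)=0$.

\begin{theoremA}
There is an integer $N$ such that the following hold for every non-Brjuno $\theta$ with all $a_n\ge N$.
\begin{enumerate}
\item {\rm(Cheraghi \cite{Cheraghi})} The set $\Lambda$ is a Cantor bouquet at $0$.
\item {\rm(Avila and Cheraghi \cite{AC})} The map $P_\theta:\Lambda\to\Lambda$ is uniquely ergodic. Thus the Dirac mass $\delta_0$ is its only invariant probability measure.
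\end{enumerate}
\end{theoremA}

By Theorem A, one can reach $0$ from the complement of $\Lambda$. A ray, however, has to avoid the whole of $J$, and the set $J\setminus\Lambda$ is dense in $J$. Our task is therefore to control the rays away from $\Lambda$.

We express this control through annulus crossings, which also appear in work of Luo, Yang and Yao \cite{LYY}. They detect the wild part of a planar compactum by the presence of infinitely many components crossing a fixed annulus \cite[Theorem 1.3]{LYY}. They show that a ray which fails to land produces such crossings \cite[Theorem 2.5]{LYY}, and that the crossings can be carried forward and backward by a branched covering \cite[Theorem 1.5]{LYY}. The distinction between finitely and infinitely many crossing components is too coarse for a Cremer Julia set, as Example \ref{one-atom} shows. We count the crossings made by one ray at a time, and average over the angle.

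Call a compact set $H\subsetneqq K$ {\bf admissible} if it has at least two points, has connected complement, contains the finite critical values of $f$, and satisfies $f(H)\subset H$. Given a closed round annulus $A$, let $N_A(t)$ be the supremum of the number of non-overlapping subarcs of $\gamma_t((0,1])$ that lie in $A$ and join its two boundary circles. All measures below are Borel probability measures.

Theorem \ref{main} will be deduced from the next three results. The first two hold for every polynomial $f$ as above.

\begin{theorem}\label{crossings}
Let $H$ be admissible. For every closed round annulus $A\subset\bbC\setminus H$ there is a constant $C_A$ such that $\int N_A\,d\nu\le C_A$ for all $\sigma$-invariant measures $\nu$. Consequently, $\nu$-almost every ray either lands at a point outside $H$ or has its limit set in $H$.
\end{theorem}

\begin{theorem}\label{approach}
If an admissible set $H$ contains a fixed point of $f$ that lies in $J$, then there is a $\sigma$-invariant measure $\nu$ such that $\Lim(t)\subset H$ for $\nu$-almost every $t$.
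\end{theorem}

\begin{theorem}\label{one-hair}
Suppose that $0$ is a Cremer point of $P_\theta$ and that $\Lambda$ is a Cantor bouquet at $0$. If a path $\gamma:(0,1]\to\bbC\setminus J$ satisfies $\dist(\gamma(s),\Lambda)\to0$ as $s\to0$, then all its accumulation points as $s\to0$ lie in a single hair of $\Lambda$.
\end{theorem}

\begin{remark}
We do not decide whether every quadratic Cremer point is accessible. Our proof gives the conclusions of Theorem \ref{main} for any non-Brjuno $\theta$ that satisfies the two conclusions of Theorem A. For control of the postcritical set without the high type condition, see the work of Dudko and Lyubich \cite{DL}.
\end{remark}

\begin{remark}
For an ergodic measure of positive entropy, almost every ray is known to land; see Przytycki \cite{Przytycki}. The measure relevant to Theorem \ref{main} has entropy zero. The expansion of the hyperbolic metric outside the postcritical set, on which Theorem \ref{crossings} rests, is classical \cite[Chapter 3]{McMullen}. A related comparison, for hyperbolic area instead of length, is used by Ye \cite{Ye}. The barriers in the proof of Theorem \ref{one-hair} are analogues of the preimages of a Siegel disk used by Petersen \cite{Petersen}.
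\end{remark}

Section 2 contains the proofs of Theorems \ref{crossings} and \ref{approach}. Section 3 establishes Theorem \ref{one-hair} and then Theorem \ref{main}. Section 4 collects examples, among them accessible Cremer cycles of every period.

\section{On the crossings of an annulus by typical external rays}

Here we prove one length estimate and derive Theorems \ref{crossings} and \ref{approach} from it.

Fix an admissible set $H$, and put $U=\bbC\setminus H$ and $U'=f^{-1}(U)$. Then $\bbC\setminus K\subset U'\subset U$. Every component of $U'$ is mapped onto $U$ and so is unbounded. Hence $U'$ is connected, and $f:U'\to U$ is an unbranched covering. Moreover $U'\ne U$. Otherwise $f(U)\subset U$, so that $J\subset H$ by Montel's theorem, and then $H=K$ because $U$ is connected.

Let $\rho$ and $\rho'$ be the densities of the hyperbolic metrics of $U$ and $U'$. On $U'$ we have
\[
\rho'(z)=\rho(f(z))\,|f'(z)|\qquad\text{and}\qquad \rho'(z)>\rho(z).
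\]
On a compact set $E\subset U$ the density $\rho$ is bounded, whereas $\rho'$ tends to infinity at every finite boundary point of $U'$. So there is a constant $\kappa_E>0$ with
\begin{equation}\label{gain}
\rho'-\rho\ge\kappa_E\quad\text{on }E\cap U'.
\end{equation}

For $m\ge0$ and $t\in\bbT$, consider the arc $S_m(t)=\gamma_t\left([d^{-m-1},d^{-m}]\right)$. We write $\ell_m(t)$ for its $\rho$-length and $|S_m(t)\cap E|$ for the Euclidean length of its part in $E$. Each $\ell_m$ is continuous on $\bbT$.

\begin{lemma}\label{length}
Let $\nu_0,\nu_1,\ldots$ be measures on $\bbT$ with $\sigma_*\nu_{n+1}=\nu_n$ for all $n$. For every compact set $E\subset U$ and all $M,k\ge0$,
\[
\kappa_E\sum_{j\ge1}\int|S_{M+j}(t)\cap E|\,d\nu_{k+j}(t)\le\int\ell_M\,d\nu_k .
\]
Moreover, $\ell_m\le\max\ell_0$ for all $m$.
\end{lemma}

\begin{proof}
The map $f$ sends $S_{m+1}(t)$ homeomorphically onto $S_m(\sigma(t))$. Hence $\ell_m(\sigma(t))$ is the $\rho'$-length of $S_{m+1}(t)$, and \eqref{gain} gives
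\[
\kappa_E\,|S_{m+1}(t)\cap E|\le\ell_m(\sigma(t))-\ell_{m+1}(t).
\]
In particular $\max\ell_{m+1}\le\max\ell_m$. Taking $m=M+j-1$ and integrating against $\nu_{k+j}$, we get
\[
\kappa_E\int|S_{M+j}(t)\cap E|\,d\nu_{k+j}(t)\le\int\ell_{M+j-1}\,d\nu_{k+j-1}-\int\ell_{M+j}\,d\nu_{k+j}.
\]
The right side telescopes when we sum over $j\ge1$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{crossings}}]
Apply Lemma \ref{length} with $M=0$ and with every $\nu_n$ equal to $\nu$. The arcs $S_0(t)$ have uniformly bounded length. So for every compact $E\subset U$ there is a constant $C(E)$, independent of $\nu$, such that
\begin{equation}\label{finite}
\int\left|\gamma_t((0,1])\cap E\right|\,d\nu(t)\le C(E).
\end{equation}
Each crossing of $A$ has length at least the width of $A$. Taking $E=A$ proves the first assertion.

It follows that, for $\nu$-almost every $t$, the number $N_A(t)$ is finite for all annuli $A\subset U$ with rational center and radii. Fix such a $t$ and suppose that $\Lim(t)$ contains a point $z\in U$. If it contained a second point $z'$, the ray would cross infinitely often a small rational annulus in $U$ that separates $z$ from $z'$. Hence the ray lands at $z$.
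\end{proof}

For Theorem \ref{approach} we need a measure for which the first alternative does not hold almost everywhere. It will come from the harmonic measures of the equipotentials, seen from the fixed point. These are not invariant, which is why Lemma \ref{length} allows a sequence of measures.

\begin{proof}[{\bf Proof of Theorem \ref{approach}}]
Let $\alpha\in H\cap J$ be a fixed point. Let $\Omega_n\supset K$ be the Jordan domain bounded by the curve $t\mapsto\gamma_t(d^{-n})$, and let $\omega_n$ be its harmonic measure at $\alpha$. Denote by $\nu_n$ the measure on $\bbT$ that corresponds to $\omega_n$ under this parametrization.

If $u$ is harmonic in $\Omega_n$ and continuous on its closure, then $u\circ f$ has the same properties on $\Omega_{n+1}=f^{-1}(\Omega_n)$, and it has the same value at $\alpha$. Therefore $f_*\omega_{n+1}=\omega_n$, that is, $\sigma_*\nu_{n+1}=\nu_n$.

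Since $\alpha\in J$, the distance from $\alpha$ to $\partial\Omega_n$ tends to zero. Beurling's projection theorem \cite[Chapter III]{GM} gives, with an absolute constant $C$ and for all $r>0$,
\[
\omega_n\left(\{z:|z-\alpha|\ge r\}\right)\le C\sqrt{\dist(\alpha,\partial\Omega_n)/r}.
\]
As $\alpha\notin U$, we obtain
\begin{equation}\label{concentrate}
\omega_n(E)\to0\quad\text{for every compact }E\subset U.
\end{equation}

Choose a sequence of integers $T\to\infty$ along which $\frac1T\sum_{n<T}\nu_n$ converges weakly to a measure $\nu^*$. This measure is $\sigma$-invariant. We claim that the Borel set $X=\{t:\Lim(t)\subset H\}$ satisfies $\nu^*(X)>0$.

Suppose not. By Theorem \ref{crossings}, $\nu^*$-almost every ray lands at a point of $U$. By \eqref{finite}, almost every such ray has finite length near its landing point, so that $\ell_m(t)\to0$. Dominated convergence yields $\int\ell_m\,d\nu^*\to0$.

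Take a compact set $E_0\subset U$ such that the angles of the rays landing in $E_0$ have $\nu^*$-measure greater than $3/4$. Choose $\delta>0$ so that the closed $2\delta$-neighborhood $E$ of $E_0$ lies in $U$. For a sufficiently large $M$, which we now fix, we have
\begin{equation}\label{choice}
\int\ell_M\,d\nu^*<\frac{\kappa_E\,\delta}{4}\qquad\text{and}\qquad\nu^*(O)>\frac34,
\end{equation}
where $O$ is the open set of angles $t$ with $\dist\left(\gamma_t(d^{-M-1}),E_0\right)<\delta$.

Let $n>M+1$. If $t\in O$ and $\gamma_t(d^{-n})\notin E$, then the arc $S_{M+1}(t)\cup\cdots\cup S_{n-1}(t)$ starts within distance $\delta$ of $E_0$ and ends outside $E$. Its part in $E$ thus has length at least $\delta$. Hence
\[
\delta\left(\nu_n(O)-\omega_n(E)\right)\le\sum_{m=M+1}^{n-1}\int|S_m(t)\cap E|\,d\nu_n(t).
\]
We sum this over $M+1<n<T$. Every pair $(m,n)$ that occurs can be written uniquely as $(M+j,k+j)$, with $j\ge1$ and $0\le k<T$. So Lemma \ref{length} gives
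\[
\frac{\delta}{T}\sum_{M+1<n<T}\left(\nu_n(O)-\omega_n(E)\right)\le\frac{1}{\kappa_E\,T}\sum_{k<T}\int\ell_M\,d\nu_k .
\]
Let $T\to\infty$ along the chosen sequence. Because $O$ is open, \eqref{concentrate} and \eqref{choice} show that the lower limit of the left side is at least $3\delta/4$. Because $\ell_M$ is continuous, the right side converges to a number less than $\delta/4$. This contradiction proves the claim.

Finally, $X\subset\sigma^{-1}(X)$ since $f(H)\subset H$, and these two sets have the same $\nu^*$-measure. The normalized restriction of $\nu^*$ to $X$ is therefore invariant, and we take it as $\nu$.
\end{proof}

\section{Typical rays that approach the postcritical set land at the Cremer point}

We now turn to Theorems \ref{one-hair} and \ref{main}. In this section $P=P_\theta$ has a Cremer point at $0$, and $\Lambda$ is a Cantor bouquet at $0$ with hairs $\Lambda_\varphi$. We may take $\Theta$ to preserve orientation. Put $\lambda=e^{2\pi i\theta}$ and $\tau(z)=-\lambda-z$. The involution $\tau$ exchanges the two preimages of any point, preserves $J$, and fixes only the critical point $c=-\lambda/2$.

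A quadratic polynomial has at most one non-repelling cycle in $\bbC$, so $P$ has no bounded Fatou component. Thus $J=K$ contains no Jordan curve, and any two of its points are joined by at most one arc in $J$. By (B1), the components of $\Lambda\setminus\{0\}$ are the sets $\Lambda_\varphi\setminus\{0\}$ with $\varphi$ in the dense set $D=\{b>0\}$.

The first lemma is known for high type \cite{Cheraghi}. We include a proof, so that nothing beyond Theorem A has to be assumed.

\begin{lemma}\label{homeo}
The map $P:\Lambda\to\Lambda$ is a homeomorphism, and $\Lambda\cap\tau(\Lambda)=\{c\}$.
\end{lemma}

\begin{proof}
Since $\Lambda$ has no isolated point, every tail of the critical orbit is dense in it. Hence $P(\Lambda)=\Lambda$. In particular $\Lambda$ contains $c$, the only preimage of the critical value. It remains to prove injectivity.

An arc in $J$ that joins a point $z\ne c$ to $\tau(z)$ is mapped onto itself by $\tau$, with reversed orientation. So it contains $c$ in its interior. It follows that $P$ is injective on every arc in $J\setminus\{c\}$.

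Suppose that $P$ is not injective on $\Lambda$. Then $\Lambda$ contains a $\tau$-invariant arc through $c$. Choose a short subarc $I$, with endpoints $a$ and $\tau(a)$, that lies in the interior of a hair $\Lambda_\varphi$ and satisfies $0\notin P(I)$. By (B2) there are directions $\varphi_k\ne\varphi$ with $\varphi_k\to\varphi$ and $b(\varphi_k)\to b(\varphi)$. Rotating the segment $\Theta(I)$ to these directions, we obtain for large $k$ arcs $I_k\subset\Lambda_{\varphi_k}$ that converge to $I$ and whose endpoints converge to $a$ and $\tau(a)$.

As $c\notin I_k$, the image $P(I_k)$ is an arc. For large $k$ it avoids $0$, so $\Theta(P(I_k))$ is a straight segment. Both endpoints of this segment tend to $\Theta(P(a))$, and its diameter tends to zero. This is impossible, because $P(I_k)$ converges to the nondegenerate set $P(I)$.
\end{proof}

Arcs that start at $0$ and are otherwise disjoint carry a cyclic order. The map $P$ respects this order, being an orientation preserving homeomorphism near $0$.

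\begin{lemma}\label{circle}
There is a homeomorphism $h$ of $\bbT$, conjugate to an irrational rotation, such that $P(\Lambda_\varphi)=\Lambda_{h(\varphi)}$ for all $\varphi\in D$.
\end{lemma}

\begin{proof}
By Lemma \ref{homeo}, $P$ permutes the components of $\Lambda\setminus\{0\}$. The induced bijection of $D$ preserves cyclic order. Since $D$ is dense, it extends to an orientation preserving homeomorphism $h$ of $\bbT$. The critical orbit is dense in $\Lambda$, so the direction of the hair containing $c$ has a dense forward orbit under $h$. By Poincar\'e's classification, $h$ is conjugate to an irrational rotation.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{one-hair}}]
We first find arcs of $J$ that stick out of $\Lambda$ in a dense set of directions. Put $c_n=(P|_\Lambda)^{-n}(c)$ for $n\ge0$. By Lemma \ref{circle}, the directions of the hairs containing these points are dense in $\bbT$. By Lemma \ref{homeo}, there is an arc $\eta_0\subset\tau(\Lambda)\subset J$ that starts at $c$ and meets $\Lambda$ only there. Since $c$ is not periodic, $P^n$ is injective near $c_n$. Lifting a short initial piece of $\eta_0$, we get an arc $\eta_n\subset J$ that starts at $c_n$. It meets $\Lambda$ only at $c_n$, because $P^n(\Lambda)=\Lambda$.

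Write $\Theta(\gamma(s))=r(s)e^{2\pi i\varphi(s)}$, with $r(s)>0$ and with $\varphi(s)\in\bbR$ continuous. It is enough to show that $\varphi(s)$ has a finite limit as $s\to0$. If it does not, there is an interval $I$ of length in $(0,1)$ such that $\varphi(s)$ runs through an integer translate of $I$ on parameter intervals arbitrarily close to $0$. Let $V$ be the open sector formed by the nonzero points with direction in the interior of $I$. Then every tail of $\Theta\circ\gamma$ has a subpath in $\overline V\setminus\{0\}$ that joins the two sides of $V$.

Choose $n$ with $\Theta(c_n)\in V$, and shorten $\eta_n$ so that $\Theta(\eta_n)\subset V$. Let $y$ be the other endpoint of $\Theta(\eta_n)$. The closed half-line $L=\{uy:u\ge1\}$ is disjoint from $\Theta(\Lambda)$, since this set is star-shaped and does not contain $y$. The path
\[
[0,\Theta(c_n)]\cup\Theta(\eta_n)\cup L
\]
joins $0$ to infinity within $V\cup\{0\}$, so it meets each of the above subpaths. Its first two pieces lie in $\Theta(J)$, which $\Theta\circ\gamma$ avoids. Hence $\Theta(\gamma(s))\in L$ for arbitrarily small $s$. This contradicts $\dist(\gamma(s),\Lambda)\to0$.
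\end{proof}

From now on we also assume that $\delta_0$ is the only invariant measure on $\Lambda$. Let $X_0$ be the Borel set of angles whose rays land at $0$.

\begin{theorem}\label{landing}
There is a non-atomic $\sigma$-invariant measure $\nu$ with $\nu(X_0)=1$.
\end{theorem}

\begin{proof}
Lemma \ref{homeo} shows that $\Lambda\ne K$. Hence $\Lambda$ is admissible, and it contains the fixed point $0\in J$. Let $\nu$ be given by Theorem \ref{approach}.

If $\Lim(t)\subset\Lambda$, then $\Lim(t)$ lies in one hair by Theorem \ref{one-hair}. Let $e(t)$ be the point of $\Lim(t)$ at which $|\Theta|$ is largest. The map $e$ is Borel, since $\Theta(e(t))$ has modulus $\limsup_{s\to0}|\Theta(\gamma_t(s))|$ and lies in the limiting direction of $\Theta(\gamma_t(s))$. Now $P$ maps each hair homeomorphically onto a hair, fixes $0$, and sends $\Lim(t)$ onto $\Lim(\sigma(t))$. Therefore
\[
P(e(t))=e(\sigma(t)).
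\]
It follows that $e_*\nu$ is an invariant measure on $\Lambda$, so it equals $\delta_0$. Thus $e(t)=0$ for $\nu$-almost every $t$, which means that $\Lim(t)=\{0\}$.

An atom of an invariant measure is a periodic point of $\sigma$, and no periodic ray lands at a Cremer point. So $\nu$ has no atoms.
\end{proof}

This already shows that the Cremer point is accessible. To identify the angles, we use the covering $z=e^{2\pi iw}$ of $\bbC\setminus\{0\}$. Let $\widetilde X_0\subset\bbR$ be the preimage of $X_0$. For $t\in\widetilde X_0$, let $L_t$ be the lift of $\gamma_t$ along which $\operatorname{Re}w\to t$ as $\operatorname{Im}w\to-\infty$. At its other end $\operatorname{Im}w\to+\infty$. Each $L_t$ divides the plane into a left part and a right part, and these curves are ordered from left to right as their indices are.

On some upper half-plane, $P$ has a univalent lift $\widetilde P$ with $\widetilde P(w)-w\to\theta$ as $\operatorname{Im}w\to+\infty$. It maps the upper end of $L_t$ onto the upper end of a curve $L_{g(t)}$, and sufficiently high up it respects the left and right parts. The map $g:\widetilde X_0\to\widetilde X_0$ is thus a strictly increasing lift of $\sigma|_{X_0}$ with $g(t+1)=g(t)+1$. So it has a rotation number $\vartheta=\lim g^n(t)/n$.

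The next lemma is a form of Naishul's theorem on the topological invariance of rotation numbers; compare \cite{PM}.

\begin{lemma}\label{rotation}
We have $\vartheta=\theta$.
\end{lemma}

\begin{proof}
Suppose that $\vartheta<\theta$. The other case follows by exchanging left and right. Fix $t\in\widetilde X_0$, and choose integers $p$ and $q\ge1$ with $g^q(t)-t<p<q\theta-2$. Put $F=\widetilde P^{\,q}-p$. If $M$ is large, then the following hold on the half-plane $\{\operatorname{Im}w>M\}$:
\begin{itemize}
\item $F$ and $F^{-1}$ are defined and change imaginary parts by less than $1$;
\item $F$ increases real parts by more than $1$, and sends points on the left of $L_t$ to points on the left of $L_t$;
\item $F^{-1}$ decreases real parts by more than $1$, and sends points on the right of $L_t$ to points on the right of $L_t$.
\end{itemize}
The curve $L_t$ meets the strip $\Sigma=\{M\le\operatorname{Im}w\le M+1\}$ in a compact set.

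Let $0\le\operatorname{Re}w\le1$, with $\operatorname{Im}w$ very large. An orbit of $w$ under $F$ or $F^{-1}$ needs at least $\operatorname{Im}w-M-1$ steps to reach $\Sigma$, and it cannot jump over $\Sigma$. If $w$ is on the left of $L_t$, its forward orbit could therefore first enter $\Sigma$ only on the right of $L_t$. So it never enters $\Sigma$, and $e^{2\pi iw}\in K$. If $w$ is on the right of $L_t$, then for the same reason its backward orbit stays above $\Sigma$.

Let $G$ be the local inverse of $P^q$ that fixes $0$. We have shown that every point near $0$ outside $K\cup\gamma_t$ has its whole $G$-orbit in the disk $\{|z|\le e^{-2\pi(M+1)}\}$. The set $K\cup\gamma_t$ is nowhere dense, so by continuity the same is true on a full neighborhood of $0$. A germ with multiplier of modulus one and uniformly bounded iterates is linearizable. Hence $P^q$ is linearizable at $0$, contrary to $0\in J$.
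\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Take $N$ from Theorem A, so that all the results of this section apply.

(1) Let $\nu$ be as in Theorem \ref{landing}. Put $\mu(t)=\nu([0,t])$ for $t\in[0,1]$, and extend $\mu$ to a continuous nondecreasing function on $\bbR$ by $\mu(t+1)=\mu(t)+1$. Let $t<t'<t+1$ belong to $\widetilde X_0$. The points of $X_0$ that $\sigma$ sends into the arc $[g(t),g(t')]$ are exactly those in the arc $[t,t']$. The invariance of $\nu$ then gives
\[
\mu(g(t'))-\mu(g(t))=\mu(t')-\mu(t).
\]
So $\mu\circ g-\mu$ is constant on $\widetilde X_0$. The constant is the rotation number of $g$, which equals $\theta$ by Lemma \ref{rotation}.

Let $t\in X_0$, viewed as a number in $[0,1)$, and suppose that $x=\mu(t)$ satisfies $x+n\theta\notin\bbZ$ for all $n\ge0$. Writing $\{\cdot\}$ for the fractional part, we have $\mu(\{2^nt\})=\{x+n\theta\}$ for all $n\ge0$. The $n$-th binary digit of $t$ equals $1$ precisely when $\{2^nt\}<\{2^{n-1}t\}$. As $\mu$ is monotone, this happens precisely when $\{x+n\theta\}<\{x+(n-1)\theta\}$. The digit is therefore $\lfloor x+n\theta\rfloor-\lfloor x+(n-1)\theta\rfloor$, and $t=t_\theta(x)$.

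Since $\nu$ has no atoms, $\mu$ carries it to Lebesgue measure on $[0,1]$. Hence $t_\theta(x)\in X_0$ for Lebesgue almost every $x$. The set $X_0$ is uncountable, because it carries a non-atomic measure.

(2) Fix $t\in X_0$. The ray $\gamma_t$ ends at $0$ and is disjoint from $\Lambda$, so it determines a cut in the cyclic order of the nondegenerate hairs. As $D$ is dense, this cut corresponds to a unique point $\psi\in\bbT$. By Lemma \ref{circle}, the cut determined by $\gamma_{\sigma^n(t)}$ corresponds to $h^n(\psi)$, and these points are dense.

Given $\varphi\ne\varphi'$ in $D$, we can thus find two rays landing at $0$ that alternate with $\Lambda_\varphi$ and $\Lambda_{\varphi'}$ in the cyclic order. Together with $0$ and $\infty$ they form a Jordan curve. This curve meets $J$ only at $0$, and it separates $\Lambda_\varphi\setminus\{0\}$ from $\Lambda_{\varphi'}\setminus\{0\}$. So distinct directions in $D$ give distinct components of $J\setminus\{0\}$.

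Finally, choose $\epsilon>0$ such that $\{b>\epsilon\}$ is nonempty. By (B2), this set has no isolated point and its closure lies in $\{b\ge\epsilon\}$. Hence $D$ contains a perfect set and has the cardinality of the continuum.
\end{proof}

\section{Examples}

The first two examples exhibit accessible Cremer points. The third is another application of Theorem \ref{crossings}, and the last compares Theorem \ref{main} with the decomposition studied in \cite{LYY}.

\begin{example}
Define $\theta$ by $a_1=N$ and $a_{n+1}=N\cdot2^{q_n}$. Then $q_n^{-1}\log q_{n+1}\ge\log2$ for all $n\ge1$, so Theorem \ref{main} applies. The critical point is not an iterated preimage of $0$. Hence each iterated preimage of $0$ is, like $0$ itself, the landing point of uncountably many rays. By \cite{SZ}, no other point is biaccessible. So the biaccessible points are exactly the iterated preimages of $0$, a countable dense subset of $J$. The same holds for every $\theta$ in Theorem \ref{main}.
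\end{example}

\begin{example}
Let $\theta$ be as in Theorem \ref{main}. Let $f$ be a monic quadratic polynomial such that $f^k$ has a quadratic-like restriction around the critical point that is hybrid equivalent to $P_\theta$ \cite{DH}. Tuning provides such an $f$ on the boundary of every hyperbolic component of the Mandelbrot set. Then uncountably many rays land at each point of the Cremer cycle of $f$.

Indeed, let $\chi$ be the hybrid conjugacy, and put $H_j=f^j(\chi^{-1}(\Lambda))$ for $0\le j<k$. Two distinct small Julia sets can meet only in a repelling periodic point \cite[Theorem 7.3]{McMullen}, and $\Lambda$ contains no such point by Theorem A(2). So the sets $H_j$ are pairwise disjoint, and their union is admissible for $f^k$. Theorem \ref{approach} gives a measure, invariant under $t\mapsto2^kt$, for which almost every limit set lies in some $H_j$. Restrict this measure to the angles belonging to one index $j$ of positive mass, normalize it, and push it forward by $t\mapsto2^{k-j}t$. For the resulting invariant measure, almost every limit set lies in $H_0$. The map $\chi$ carries the tails of these rays to paths to which Theorem \ref{one-hair} applies. The proof of Theorem \ref{landing}, applied to these paths, shows that almost every ray lands at $\chi^{-1}(0)$ and that the measure has no atoms. Applying $f$ gives the other points of the cycle.
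\end{example}

\begin{example}
Let $f$ have connected Julia set, and suppose that the closure $H$ of the orbits of its finite critical values is totally disconnected and has at least two points. Then $H$ is admissible, and every continuum in $H$ is a point. By Theorem \ref{crossings}, $\nu$-almost every ray lands for every invariant measure $\nu$. No assumption on the entropy of $\nu$ or on the local connectedness of $J$ is needed.
\end{example}

\begin{example}\label{one-atom}
Let $J$ be as in Theorem \ref{main}. By \cite[Theorem 1.3]{LYY}, two points of $J$ are related under the closed Sch\"onflies relation if, after any two small disks about them are removed from $J$, infinitely many components meet both boundary circles. The {\bf atoms} of $J$ are the classes of the smallest closed equivalence relation containing this relation, and $P_\theta$ maps each atom onto an atom \cite[Theorem 1.1]{LYY}.

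Let $z\in\Lambda\setminus\{0\}$. By (B2), every disk about $z$ meets infinitely many hairs, and we have seen that these lie in distinct components of $J\setminus\{0\}$. So $z$ is related to $0$, and the atom $Y$ of $0$ contains $\Lambda$. Clearly $P_\theta(Y)=Y$. Any atom that is mapped onto $Y$ must contain the critical point, and hence equals $Y$. Thus $Y$ is completely invariant, and $Y=J$. This agrees with the theorem of Blokh and Oversteegen \cite{BO} that a quadratic Julia set with a Cremer fixed point has no nondegenerate locally connected monotone image. So $J$ consists of a single atom, although its cut points are dense.
\end{example}

\end{document}
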